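\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{The Sharp Exponent for Equilateral Triangles and Simplices in the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_r(n,d)$ denote the largest size of a subset of $\{0,1\}^n$ with no $r$ points at pairwise Hamming distance $d$. Using a coupling argument, we determine the exponential growth rate of $M_r(n,d)$ for every $r$ and every even $d\ge n/2$. This gives the sharp form of the theorem of Frankl and R\"odl on pairwise orthogonal $\pm1$ vectors. For equilateral triangles, when $4\mid n$, we obtain
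\[
M_3(n,n/2)=\left(2\varphi^{-1/4}+o(1)\right)^n=(1.7733\ldots+o(1))^n,
\]
where $\varphi$ is the golden ratio. We also remove the prime power hypothesis from the Frankl--Wilson theorem, up to a subexponential factor, whenever the forbidden intersection is at most the typical one. In particular, the largest family of subsets of an $n$-element set with no intersection of size $\lfloor n/4\rfloor$ has $(1.9378\ldots+o(1))^n$ members.
\end{abstract}

\maketitle

\section{Introduction}

Let $M_r(n,d)$ be the largest size of a subset of $\{0,1\}^n$ with no $r$ points at pairwise Hamming distance $d$. Let $m_r(n,k,t)$ be the largest size of a family of $k$-subsets of $[n]$ with no $r$ distinct members whose pairwise intersections all have size $t$. Larman and Rogers \cite{LR} were led to the quantity $M_2(n,n/2)$, for $4\mid n$, by the chromatic number of $\R^n$. In 1981 Frankl and Wilson \cite{FW} showed that this chromatic number grows exponentially, by proving that
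\begin{equation}\label{eq:FW}
m_2(n,k,t)\le\binom{n}{k-t-1}
\end{equation}
when $k>2t$ and $k-t$ is a prime power. When $n/4$ is a prime power it follows that
\begin{equation}\label{eq:had}
M_2(n,n/2)=\left(4\cdot 3^{-3/4}+o(1)\right)^n=(1.7547\ldots+o(1))^n,
\end{equation}
and for these $n$ the exact value is known \cite{F86,IT}.

For other $n$ the known bounds are much weaker. Erd\H{o}s conjectured that a family of subsets of $[n]$ with no intersection of size $\lfloor n/4\rfloor$ has at most $(2-\epsilon)^n$ members. Frankl and R\"odl \cite{FR} proved this in 1987 with the bound $1.99^n$. Keevash and Long \cite{KL} deduced the Frankl--R\"odl theorem from \eqref{eq:FW} by writing $k-t$ as a sum of primes. The most efficient such deduction, due to Kupavskii, Sagdeev and Zakharov \cite{KSZ}, loses a factor of three or four in the exponent of the density. For odd $n/4$ it gives $1.915$ in place of $1.7547$. See \cite{AKKR} for a recent account.

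Frankl and R\"odl also proved that $M_r(n,n/2)\le(2-\epsilon_r)^n$ for every $r$ when $4\mid n$ and $n$ is large, and concluded that regular simplices are exponentially Ramsey. Naslund \cite{N} used the slice rank to improve the resulting bound for equilateral triangles, and further improvements appear in \cite{KSZ,AKKR}. To our knowledge the correct value of $\epsilon_r$ was not known for any $r\ge3$, even under a primality hypothesis.

In this paper we find these exponents. Write $H(p)=-p\log p-(1-p)\log(1-p)$, with natural logarithms. Let $g_r$ be the concave function on $[0,1]$ that linearly interpolates the values
\[
g_r(j/r)=j(r-j)\Big/\binom r2,\qquad j=0,1,\dots,r.
\]
For $\delta\ge 0$ put
\[
h_r(\delta)=\max\left\{\E H(p):\ \E g_r(p)\le\delta\right\},
\]
where $p$ ranges over random variables with values in $[0,1]$. The function $h_r$ is continuous and nondecreasing.

\begin{thm}\label{thm:cube}
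Fix $r\ge2$. Uniformly over even $d$ with $n/2\le d\le n$, we have
\[
M_r(n,d)=\exp\left(nh_r(d/n)+o(n)\right).
\]
In particular $M_2(n,d)=\binom n{d/2}e^{o(n)}$, and with $\varphi=\frac{1+\sqrt5}2$,
\[
M_3(n,d)=2^n\varphi^{-(n-3d/2)+o(n)}\qquad\text{for } n/2\le d\le 2n/3.
\]
\end{thm}

Thus \eqref{eq:had} holds for all multiples of $4$. By covering the cube with random translates of an extremal set, we also see that $(\varphi^{1/4}+o(1))^n$ colors are necessary and sufficient to color $\{0,1\}^n$ with no monochromatic equilateral triangle of side $n/2$.

\begin{thm}\label{thm:slice}
Uniformly over $k,t$ with $\max(0,2k-n)\le t\le k^2/n$, we have
\[
m_2(n,k,t)=\binom n{k-t}e^{o(n)}.
\]
\end{thm}

\begin{cor}\label{cor:erdos}
For $0\le t\le 3n/10$, the largest family of subsets of $[n]$ in which no two members meet in exactly $t$ elements has size
\[
\binom{n}{\lfloor (n-t)/2\rfloor}e^{o(n)}.
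\]
For $t=\lfloor n/4\rfloor$ this is $(1.9378\ldots+o(1))^n$.
\end{cor}

The upper bounds are the new part. The lower bounds come from standard constructions; see \cite{AKKR} and its references for $r=2$. Our method does not reach the remaining range $k^2/n<t<k/2$ of \eqref{eq:FW}. It also gives no new bound for colorings of all of $\R^n$, where the work of Davies \cite{D} goes beyond what the cube yields here.

The proof has three parts. We first sample $r$ points of a large set one coordinate at a time, with a parameter that controls how strongly they repel each other. Sequential couplings of this kind were used by Marton \cite{M}, and at full strength ours gives an entropy form of Kleitman's diameter theorem \cite{K}. We then show that, on an event of positive probability, all the distances concentrate near a single value which is continuous in the parameter. This produces an approximately regular simplex of the right size. Finally, we sample the points in different orders, so that they can be altered on a small set of coordinates without changing their inner products elsewhere. On that set the original Frankl--R\"odl theorem corrects the error, and its constant does not affect the exponent.

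\section{The Coupling Method}

Fix a probability measure $\gamma$ of full support on a finite set $\Omega$. A \emph{coupling} is a probability measure on $\Omega^r$ all of whose marginals are $\gamma$. We begin with a known form of reverse hypercontractivity (compare \cite{MOS}), and include a short proof.

\begin{lem}\label{lem:hit}
If the coupling $\pi$ has full support, then there is $C$ such that $\pi^n(F^r)\ge\gamma^n(F)^C$ for all $n$ and all $F\subset\Omega^n$.
\end{lem}

\begin{proof}
Write $\mathrm{KL}$ for relative entropy. Any probability measures $\nu_1,\dots,\nu_r$ on $\Omega$ are the marginals of some $\tilde\pi$ with
\[
\mathrm{KL}(\tilde\pi\|\pi)\le C_0\sum_a\mathrm{KL}(\nu_a\|\gamma),
\]
where $C_0=C_0(\pi)$. Indeed, if all $\nu_a$ are close to $\gamma$, take $\tilde\pi=\pi+\bigotimes_a\nu_a-\gamma^r$. This is nonnegative, its relative entropy is $O(\sum_a\|\nu_a-\gamma\|_1^2)$, and Pinsker's inequality applies. Otherwise take $\tilde\pi=\bigotimes_a\nu_a$, whose relative entropy is $O(1)$.

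Now sample $r$ points from $\gamma^n(\,\cdot\mid F)$ one coordinate at a time, joining the conditional laws in this way. The resulting law $\Pi$ is supported on $F^r$, and so by the chain rule
\[
-\log\pi^n(F^r)\le\mathrm{KL}(\Pi\|\pi^n)\le-C_0r\log\gamma^n(F).\qedhere
\]
\end{proof}

In the next two lemmas, and in the proof of Proposition \ref{prop:main}, the objects depend on $n$, which runs through an infinite sequence. Limits are taken along a fixed nonprincipal ultrafilter. For $u,v\in\R^n$ we write $u\cdot v=\langle u,v\rangle/n$ and $|u|^2=u\cdot u$.

Let $\xi$ have law $\gamma^n$, and let $\zeta$ be independent and uniform on $[0,1]^n$. Let $\mathcal L$ be the space of sequences of $\R^n$-valued functions $f(\xi,\zeta)$ with $\E|f|^2$ bounded, with inner product $\lim\E f\cdot\psi$, modulo sequences of norm zero. As an ultraproduct of Hilbert spaces, $\mathcal L$ is a Hilbert space.

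Take an orthonormal basis $(e_\alpha)$ for the mean zero functions on $\Omega$. For a set $S$ of pairs $(i,\alpha)$ with distinct coordinates $i$, let $e_S(\xi)=\prod_{(i,\alpha)\in S}e_\alpha(\xi_i)$. A function $\sum_{|S|=D}f_Se_S(\xi)$ is \emph{homogeneous of degree $D$}. Sequences of these form a closed subspace $\mathcal P_D$ of $\mathcal L$, and we always represent its elements by such sequences. By hypercontractivity \cite[Chapter 10]{OD}, every moment of a function of bounded degree is bounded in terms of its second moment. Minkowski's inequality extends this to vector-valued functions.

\begin{defn}
An element $f\in\mathcal P_D$ is \emph{flat} if it is orthogonal to $c\psi$ whenever $1\le j\le D$, $\psi\in\mathcal P_{D-j}$, and $c$ is an $L^2$-bounded sequence of real-valued homogeneous functions of degree $j$. Let $\mathcal F$ be the linear span of the flat elements of all degrees.
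\end{defn}

This is a vector-valued version of the contraction condition of Nualart and Peccati \cite{NP}, and of the eigenregularity of De and Servedio \cite{DS}.

We identify a symmetric coupling on $\Omega^2$ with its self-adjoint Markov operator $K$. Given $K$, we draw the pairs $(\xi_i,\xi_i')$ independently from it, and take an independent copy $\zeta'$ of $\zeta$. A prime denotes evaluation at $(\xi',\zeta')$, and $Kf=\E[f'\mid\xi]$.

\begin{lem}\label{lem:flat}
For every symmetric coupling $K$ and all $f,\psi\in\mathcal F$, we have $Kf\in\mathcal F$ and $\operatorname{Var}(f\cdot\psi')\to0$.
\end{lem}

\begin{proof}
We may suppose that $f$ and $\psi$ are flat. Choose the basis so that $Ke_\alpha=\lambda_\alpha e_\alpha$, and write $Ke_S=\lambda_Se_S$. Set $f_{S\cup T}=0$ if $S$ and $T$ share a coordinate. Consider the operators
\[
N_j^f\colon(c_T)_{|T|=j}\longmapsto\Big(\sum_Tc_Tf_{S\cup T}\Big)_S .
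\]
Their Hilbert--Schmidt norms are bounded, and flatness says exactly that their operator norms tend to zero for $j\ge1$. Since $\lambda_{S\cup T}=\lambda_S\lambda_T$ and $|\lambda_S|\le1$, the element $Kf$ is flat.

Expand $f\cdot\psi'$, and split each factor $e_\alpha(\xi_i)e_\alpha(\xi_i')$ into its mean $\lambda_\alpha$ and a function of mean zero. We obtain
\[
f\cdot\psi'=\sum_{T,U}b_{T,U}w_{T,U},\qquad b_{T,U}=\sum_S\lambda_S\,f_{S\cup T}\cdot\psi_{S\cup U}.
\]
Here $w_{T,U}$ is a product, over the coordinates $i$ occurring in $T$ or $U$, of bounded mean zero functions of $(\xi_i,\xi_i')$. Products on different sets of coordinates are orthogonal, and each set of coordinates carries $O(1)$ of them. So the variance is at most a constant times the sum of $b_{T,U}^2$ over $(T,U)\ne(\emptyset,\emptyset)$. For $|T|=j$ and $|U|=l$, the matrix $(b_{T,U})$ is $(N_j^f)^*\operatorname{diag}(\lambda_S)N_l^\psi$. Its Hilbert--Schmidt norm tends to zero unless $j=l=0$.
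\end{proof}

The next lemma is the source of both the continuity and the equality of the distances. The event $E$ in it does not depend on $K$.

\begin{lem}\label{lem:sync}
Let $x=x(\xi,\zeta)$ take values in $\{0,1\}^n$, let $G$ be an event determined by $(\xi,\zeta)$ with $\lim\PP(G)>0$, and let $0<\eta<1$. Then there are an event $E\subset G$ determined by $(\xi,\zeta)$, with $\lim\PP(E)>0$, and a continuous function $Q$ on symmetric couplings, such that
\[
\PP\left(E\cap E'\cap\{|x\cdot x'-Q(K)|>\eta\}\right)\to0
\]
for every symmetric coupling $K$ of full support.
\end{lem}

\begin{proof}
Let $V\subset\mathcal F$ be a finite-dimensional subspace with orthonormal basis $(f_l)$, and put $x_V=\sum_l(x\cdot f_l)f_l$. Lemma \ref{lem:flat}, with $\xi'=\xi$, shows that the Gram matrix $(f_l\cdot f_m)$ tends to the identity in probability, and hence in every $L^p$ with $p<\infty$. Therefore, up to errors tending to zero in these norms,
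\[
|x_V|^2=\sum_l(x\cdot f_l)^2,\qquad |x-x_V|^2=|x|^2-|x_V|^2,\qquad (x-x_V)\cdot f=0\quad(f\in V).
\]
In $\mathcal L$ we have $\|x_V\|\le1$, and $\|x_W-x_V\|^2=\|x_W\|^2-\|x_V\|^2$ when $V\subset W$. Thus the net $x-x_V$ converges to some $z\in\mathcal L$. Pointwise projection to the unit ball is a contraction of $\mathcal L$ fixing each $x-x_V$, so we may represent $z$ with $|z|\le1$ everywhere. The closed subspace
\[
\mathcal N=\{\psi\in\mathcal L:\ \E(z\cdot\psi)^2\to0\}
\]
contains $\mathcal F$.

We claim that $\mathcal N$ contains every $\mathcal P_D$. This is clear for $D=0$, and we argue by induction. Let $c\psi$ be a product as in the definition of flatness. Since $\psi\in\mathcal N$, and all moments are bounded, $c\psi\in\mathcal N$. Its components of degree less than $D$ lie in $\mathcal N$, and hence so does its component of degree $D$. An element of $\mathcal P_D$ orthogonal to $\mathcal N\cap\mathcal P_D$ is therefore flat. It then lies in $\mathcal N$, and so is zero. This proves the claim.

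Let $K$ have full support, so that its norm on mean zero functions is some $\lambda<1$. We next show that
\begin{equation}\label{eq:null}
\E(z\cdot x')^2\to0,\qquad \E(z\cdot f')^2\to0\quad(f\in\mathcal F).
\end{equation}
With $\psi_i=K(x_ix)$, the Cauchy--Schwarz inequality gives
\[
\E(z\cdot x')^2=\frac1n\sum_i\E\left[z_i\,(z\cdot\psi_i)\right]\le\max_i\left(\E(z\cdot\psi_i)^2\right)^{1/2}.
\]
Choose a maximizing $i$ for each $n$. The part of $\psi_i$ of degree at most $D$ lies in $\mathcal N$, and the rest has norm at most $\lambda^D$. Letting $D\to\infty$ proves the first limit.

For the second, $Kf\in\mathcal N$, so it is enough to treat $v'=f(\xi')-Kf(\xi)$. Let $v''$ be a conditionally independent copy of $v'$ given $\xi$. Then $v'\cdot v''$ has mean zero, and its variance tends to zero by Lemma \ref{lem:flat} applied to $K^2$, $K$ and the identity. Bounding the conditional covariance of $v'$ by its Hilbert--Schmidt norm, we get
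\[
\E(z\cdot v')^2\le\left(\E(v'\cdot v'')^2\right)^{1/2}\to0 .
\]

Finally, choose $V$ so that $\lim\PP(|x-z-x_V|>\eta/20)<\lim\PP(G)$. With probability tending to one, the vector $(x\cdot f_l)_l$ lies in the ball of radius $2$. Covering this ball by finitely many balls of radius $\eta/20$, we find $f\in V$ such that
\[
E=G\cap\{|x-z-f|\le\eta/8\}
\]
has $\lim\PP(E)>0$. On $E\cap E'$ we have $|f|\le3$, and
\[
x\cdot x'-f\cdot f'=z\cdot x'+f\cdot z'+(x-z-f)\cdot x'+f\cdot(x'-z'-f').
\]
The first two terms on the right tend to zero in probability by \eqref{eq:null} and symmetry. The last two contribute at most $\eta/2$. By Lemma \ref{lem:flat} we may take $Q(K)=\lim\E f\cdot Kf$, which is continuous in $K$ because $f$ has bounded degree.
\end{proof}

To pass from approximate to exact inner products we use the following case of the Frankl--R\"odl theorem.

\begin{lem}\label{lem:FR}
There is $\epsilon_*>0$ such that the following holds for large $m$. If $B,B'\subset\{0,1\}^m$ satisfy $|B||B'|>e^{-\epsilon_*m}4^m$, then every integer in $[m/8,3m/8]$ equals $\langle y,y'\rangle$ for some $y\in B$ and $y'\in B'$.
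\end{lem}

\begin{proof}
See \cite[Theorem 1.4]{FR}.
\end{proof}

We identify a product measure $q$ on $\{0,1\}^m$ with its vector of means $(q_i)$. We write $\langle u,v\rangle_I=\sum_{i\in I}u_iv_i$.

\begin{lem}\label{lem:local}
For $r\ge2$ and $0<c<1/2$ there is $0<\epsilon<1$ such that the following holds for large $m$. Let $q^1,\dots,q^r$ be product measures on $\{0,1\}^m$. Suppose that for each $a<b$ there are at least $cm$ coordinates $i$ with $q^a_i,q_i^b\in[c,1-c]$. Let $q^a(B^a)\ge e^{-\epsilon m}$ for each $a$, and let $t_{ab}$ be integers with $|t_{ab}-\langle q^a,q^b\rangle|\le\epsilon m$. Then there are $y^a\in B^a$ with $\langle y^a,y^b\rangle=t_{ab}$ for all $a<b$.
\end{lem}

\begin{proof}
Choose disjoint sets $I_{ab}$, each consisting of $\lfloor cm/r^2\rfloor$ of the coordinates provided for the pair $a,b$. Sample $y^a$ from $q^a$, independently for different $a$. For $i\in I_{ab}$, generate each of $y_i^a$ and $y_i^b$ by using a fair coin with probability $2c$, and a suitably biased coin otherwise. Let $J_{ab}=J_{ba}$ be the set of $i\in I_{ab}$ at which both coins are fair.

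Let $\mathcal V$ record the choices of coins, and all the bits other than $y^a_i,y^b_i$ with $i\in J_{ab}$. Given $\mathcal V$, the $y^a$ are independent and uniform on subcubes. Let $L^a$ be the list of numbers $\langle y^a,y^b\rangle_{J_{ae}}$ with $a,b,e$ distinct. It is a function of $\mathcal V$ and $y^a$, and $L=(L^a)_a$ takes at most $(m+1)^{r^3}$ values. The inner product $\ell_{ab}$ of $y^a$ and $y^b$ outside $J_{ab}$ is determined by $\mathcal V$ and $L$.

Put $c'=c^3/r^2$ and suppose that $\epsilon\le c'/32$. By Hoeffding's inequality there is $c''=c''(c,r)>0$ such that, with probability at least $1-e^{-c''m}$,
\begin{equation}\label{eq:good}
|J_{ab}|\ge c'm,\qquad \left|t_{ab}-\ell_{ab}-\tfrac14|J_{ab}|\right|\le\tfrac18|J_{ab}|\qquad\text{for all }a<b.
\end{equation}
The probability that $y^a\in B^a$ for all $a$ is at least $e^{-r\epsilon m}$. So, if $r\epsilon<c''$, we can fix values of $\mathcal V$ and $L$ satisfying \eqref{eq:good} for which, for every $a$, the elements of $B^a$ consistent with $\mathcal V$ and $L^a$ have density at least $e^{-2r\epsilon m}$ in $\prod_{b\ne a}\{0,1\}^{J_{ab}}$.

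Now treat the blocks $J_{ab}$ in turn. If a set has density $\alpha$ in a product, then at least an $\alpha/2$ proportion of the values on one factor have fibers of density at least $\alpha/2$. For small $\epsilon$, Lemma \ref{lem:FR} lets us choose such values of $y^a$ and $y^b$ on $J_{ab}$ with inner product $t_{ab}-\ell_{ab}$. We pass to their fibers and continue. All densities stay above $2^{-r}e^{-2r\epsilon m}$, so the process can be completed.
\end{proof}

\section{Main Result}

Both upper bounds will follow from the next proposition. Write $\bar H(p)=H(\min(p,1/2))$, which is concave and nondecreasing on $[0,\infty)$.

\begin{prop}\label{prop:main}
Fix $r\ge2$. Let $k\le n/2$ and $0\le t\le k^2/n$, and put $\kappa=k/n$ and $\delta=2(k-t)/n$. Then, uniformly in $k$ and $t$,
\[
\frac1n\log m_r(n,k,t)\le\max\left\{h_r(\delta),\ \Big(1-\frac1r\Big)H(\kappa)+\frac1{r^2}\bar H(r\kappa)\right\}+o(1).
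\]
\end{prop}

\begin{proof}
Suppose not, and take a sequence of counterexamples $A\subset\{0,1\}^n$. From now on $\kappa,\tau,\delta,h$ denote the limits of $k/n$, $t/n$, $2(k-t)/n$ and $\frac1n\log|A|$. For some $0<\epsilon_0<1$ we have
\begin{equation}\label{eq:hyp}
h>h_r(\delta+\epsilon_0),\qquad h>\Big(1-\frac1r\Big)H(\kappa)+\frac1{r^2}\bar H(r\kappa).
\end{equation}
In particular $\kappa>0$ and $t<k$, so points of $A$ with inner product $t$ are distinct. We will find $r$ such points. Constants are chosen in the order $\epsilon_0,u,c,\epsilon,\beta,\eta$.

\smallskip
\emph{Step 1: Independent points.}
Let $b(B)$ be the barycenter of a nonempty $B\subset A$. Replace $A$ by a subset maximizing $\|b(B)\|_2^2+\sqrt n\log|B|$. This lowers $\log|A|$ by at most $\sqrt n$. Put $b=b(A)$. If $A$ is split into two parts with proportions $\alpha_j$ and barycenters $b_j$, then maximality gives
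\[
\sum_j\alpha_j\|b_j-b\|_2^2=\sum_j\alpha_j\|b_j\|_2^2-\|b\|_2^2\le\sqrt n .
\]
Let $x$ be uniform on $A$, and let $\|v\|_2^2\le n$. Splitting by the sign of $\langle x-b,v\rangle$ gives $\E|\langle x-b,v\rangle|\le n^{3/4}$. Hence, for independent uniform $x,y\in A$,
\begin{equation}\label{eq:indep}
\E\left|\langle x,y\rangle-\|b\|_2^2\right|\le2n^{3/4},\qquad\text{where }\|b\|_2^2\ge k^2/n\ge t.
\end{equation}

\smallskip
\emph{Step 2: A set of adjustable coordinates.}
Let $R_u\subset[n]$ contain each element independently with probability $u$. Put $\Psi_n(u)=\frac1n\E\,\mathrm H(x_{R_u})$, where $\mathrm H$ is Shannon entropy and the expectation is over $R_u$. Then
\[
\Psi_n'(u)=\frac1n\sum_i\E\,\mathrm H(x_i\mid x_{R_u\setminus\{i\}})
\]
is nonincreasing and lies in $[0,\log2]$. So $\Psi=\lim\Psi_n$ is concave and Lipschitz, with $\Psi(u)\le uH(\kappa)$ and $\Psi(1)=h$. By \eqref{eq:hyp} there is $u\in(1-1/r,1)$ at which $\Psi$ is differentiable and
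\begin{equation}\label{eq:der}
\Psi'(u)>\frac1r\bar H(r\kappa).
\end{equation}

Let $J$ be an independent random set of density $\beta$, and let $R=R_u\setminus J$. Let $\nu$ be the law of $x_J$ given $x_R$, and let $q$ be the product measure with the same means. By concavity and differentiability at $u$, both
\[
\lim_n\frac{\E\sum_{i\in J}H(q_i)}{\beta n}=\lim_n\Psi_n'(u-u\beta)
\]
and
\[
\lim_n\frac{\E\,\mathrm H(x_J\mid x_R)}{\beta n}=\frac{\Psi(u-u\beta+\beta)-\Psi(u-u\beta)}\beta
\]
tend to $\Psi'(u)$ as $\beta\to0$.

Call $i\in J$ \emph{free} if $c\le q_i\le1-c$, and let $\omega\beta n$ be the expected number of free coordinates. Since $\E\sum_{i\in J}q_i=\beta k$, Jensen's inequality gives
\[
\frac{\E\sum_{i\in J}H(q_i)}{\beta n}\le H(c)+\omega\bar H\Big(\frac k{\omega n}\Big).
\]
The last term is continuous and nondecreasing in $\omega$. So by \eqref{eq:der} we can fix $c>0$ such that $\lim\omega\ge1/r+4c$ for all small $\beta$. As $|J|$ is concentrated near $\beta n$, the event
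\begin{equation}\label{eq:G1}
\text{at least $(1/r+c)|J|$ coordinates are free}
\end{equation}
has limiting probability at least $3c$.

Let $\epsilon$ be given by Lemma \ref{lem:local} with $c/r$ in place of $c$, and put $\epsilon_1=\epsilon^2/16$. The mean of $\log(\nu(x_J)/q(x_J))$ is $\E\sum_{i\in J}H(q_i)-\E\,\mathrm H(x_J\mid x_R)$, and its negative part has mean at most $1$. By Markov's inequality we can therefore fix $0<\beta\le\epsilon_0/4$ so small that
\begin{equation}\label{eq:G2}
\nu(x_J)\le e^{\epsilon_1|J|}q(x_J)
\end{equation}
fails with limiting probability at most $c$. Let $G$ be the event that \eqref{eq:G1} and \eqref{eq:G2} both hold. By averaging, we fix $J$, of size $m=(\beta+o(1))n$, for which $\PP(G)\ge c$.

\smallskip
\emph{Step 3: The coupling.}
Let $\Omega=\{0,1\}\times\{0,\dots,r-1\}$, and write $\xi_i=(o_i,\rho_i)$. Under $\gamma$, the bit $o_i$ equals $1$ with probability $1-u$, and the \emph{rank} $\rho_i$ is independent and uniform. Put
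\[
R=\{i\notin J:o_i=0\},\qquad O=\{i\notin J:o_i=1\}.
\]
We generate $x=x(\xi,\zeta)$ by running through $R$, then $J$, then $O$, each in increasing order. Let $p_i$ be the probability that a uniform point of $A$ has a one at $i$, given the coordinates generated so far. We set $x_i=1$ exactly when
\[
\zeta_i<p_i\quad(i\in J),\qquad \frac{\rho_i+\zeta_i}r<p_i\quad(i\notin J).
\]
Given the bits $o_i$, the point $x$ is uniform on $A$. So $(R,x)$ has the same law as in Step 2, and $G$ is an event determined by $(\xi,\zeta)$.

Let $\theta=\epsilon_1\beta/4$ and $s_1=1-\epsilon_0/8$. For $0\le s\le s_1$ define a coupling $\pi_s$ on $\Omega^r$ by two independent rules.
\begin{itemize}
\item With probability $\theta$ the $r$ bits are independent. Otherwise at most one of them equals $1$, each doing so with probability $1-u<1/r$.
\item With probability $s$ the $r$ ranks are a uniformly random permutation of $0,\dots,r-1$. Otherwise they are independent.
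\end{itemize}
This coupling is exchangeable and has full support. Let $K_s$ be its marginal on any two factors. Draw $(\xi^1,\dots,\xi^r)$ from $\pi_s^n$, take independent $\zeta^1,\dots,\zeta^r$, and put $x^a=x(\xi^a,\zeta^a)$. We use the superscript $a$ in the same way for all the objects above.

At $s=0$ the points $x^a$ are independent and uniform on $A$, as we see by conditioning on all the bits. To treat $s=s_1$, condition on the bits and consider a single point. Given the earlier steps, for $i\notin J$ the mean of $(r-1-2\rho_i)x_i$ is $\frac{r-1}2g_r(p_i)$. Indeed, both expressions equal $j(r-j)/r$ at $p_i=j/r$, and both are linear in between. Also
\[
\log|A|=\sum_i\left(-x_i\log p_i-(1-x_i)\log(1-p_i)\right),
\]
and the $i$th term has conditional mean $H(p_i)$ and bounded conditional variance. By Chebyshev's inequality for martingales, $\frac1n\sum_iH(p_i)\to h$ in probability. The definition of $h_r$ and \eqref{eq:hyp} then force $\frac1n\sum_ig_r(p_i)>\delta+\epsilon_0$ with probability tending to one. A second use of Chebyshev's inequality shows that, with probability tending to one,
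\[
\sum_{i\notin J}(r-1-2\rho_i)x_i\ge\frac{r-1}2(\delta+\epsilon_0-\beta-o(1))n.
\]
If the ranks at $i$ form a permutation, and $j$ of the $x_i^a$ equal $1$, then
\[
\sum_a(r-1-2\rho_i^a)x_i^a\le j(r-j)=\sum_{a<b}|x^a_i-x^b_i|.
\]
At the other $(1-s_1+o(1))n$ coordinates the left side is at most $r(r-1)$. So the average Hamming distance between the $x^a$ is at least $(\delta+\epsilon_0-\beta-2(1-s_1)-o(1))n$. Since all points have weight $k$, at $s=s_1$ we have, with probability tending to one,
\begin{equation}\label{eq:top}
\binom r2^{-1}\sum_{a<b}x^a\cdot x^b\le\tau-\frac{\epsilon_0}4+o(1).
\end{equation}

\smallskip
\emph{Step 4: An approximate simplex.}
Let $w\in\{0,1\}^n$ be the indicator of the set of free coordinates, and fix
\[
0<\eta<\min\left\{\frac{\epsilon_0}8,\ \frac{\epsilon\beta}6,\ \frac{c\beta}{2r}\right\}.
\]
Apply Lemma \ref{lem:sync} to $x$ and $G$, and then to $w$ and the resulting event. We obtain one event $E\subset G$, a function $Q$ for $x$, and a function $\tilde Q$ for $w$. Lemma \ref{lem:hit}, applied to $F=\{\xi:\PP(E\mid\xi)\ge\PP(E)/2\}$, shows that for each fixed $s$ the event $E^1\cap\dots\cap E^r$ has positive limiting probability. On this event, apart from a set whose probability tends to zero, for all $a<b$ we have
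\[
|x^a\cdot x^b-Q(K_s)|\le\eta,\qquad|w^a\cdot w^b-\tilde Q(K_s)|\le\eta .
\]
Now \eqref{eq:indep} gives $Q(K_0)\ge\tau-\eta$, and \eqref{eq:top} gives $Q(K_{s_1})\le\tau-\eta$. By continuity we can fix $s$ with $Q(K_s)=\tau-\eta$.

By \eqref{eq:G1} and the inequality $\binom j2\ge j-1$, we have $\sum_{a<b}\langle w^a,w^b\rangle\ge rcm$ on our event. The terms of this sum differ by at most $2\eta n$. Thus, with positive limiting probability, every $G^a$ holds and
\begin{equation}\label{eq:approx}
|\langle x^a,x^b\rangle-t|\le3\eta n\le\frac{\epsilon m}2,\qquad\langle w^a,w^b\rangle\ge\frac{cm}r\qquad\text{for all }a<b.
\end{equation}

\smallskip
\emph{Step 5: An exact simplex.}
Let $\mathcal W$ record all the $\xi^a$, and the $\zeta_i^a$ with $i\in R^a$. It determines $x^a_{R^a}$, $\nu^a$ and $q^a$. Given $\mathcal W$, the points $x^a$ are independent, and $x_J^a$ has law $\nu^a$. By \eqref{eq:G2} and Hoeffding's inequality, the probability that $G^a$ and $G^b$ hold but
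\begin{equation}\label{eq:mean}
|\langle x^a,x^b\rangle_J-\langle q^a,q^b\rangle|\le\frac{\epsilon m}2
\end{equation}
fails is at most $2e^{2\epsilon_1m-\epsilon^2m/2}$, which tends to zero.

Let $Y$ be the set of coordinates that lie in at least two of the sets $O^a$. It is determined by $\mathcal W$, and $|Y|\le2\theta n$ with probability tending to one. For $b\ne a$ we have $O^a\setminus Y\subset R^b$, so $\mathcal W$ determines the map
\[
\sigma^a(y)=\left(y_Y,\ \left(\langle y,x^b\rangle_{O^a\setminus Y}\right)_{b\ne a}\right).
\]
When $|Y|\le2\theta n$, this map takes at most $2^{2\theta n}(n+1)^r\le e^{\epsilon_1m/2}$ values. For each value $\sigma$ put
\[
A^a(\sigma)=\{y\in A:\ y_{R^a}=x^a_{R^a},\ \sigma^a(y)=\sigma\},\qquad B^a(\sigma)=\{y_J:y\in A^a(\sigma)\}.
\]
By \eqref{eq:G2},
\[
\PP\left(G^a\cap\{\sigma^a(x^a)=\sigma\}\mid\mathcal W\right)\le e^{\epsilon_1m}q^a(B^a(\sigma)).
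\]
Write $A^a$ and $B^a$ for the sets with $\sigma=\sigma^a(x^a)$. Summing over $\sigma$, we see that the probability that $G^a$ holds but
\begin{equation}\label{eq:dense}
q^a(B^a)\ge e^{-\epsilon m}
\end{equation}
fails tends to zero. Hence there is an outcome satisfying \eqref{eq:approx}, \eqref{eq:mean} and \eqref{eq:dense} for all $a$ and $b$.

Lemma \ref{lem:local} now applies with $t_{ab}=t-\langle x^a,x^b\rangle_{[n]\setminus J}$, and gives $y^a\in A^a$ with $\langle y^a,y^b\rangle_J=t_{ab}$. The complement of $J$ is partitioned into
\[
Y,\qquad O^a\setminus Y,\qquad O^b\setminus Y,\qquad (R^a\cap R^b)\setminus Y.
\]
By the definition of $A^a$ and $A^b$, the pairs $y^a,y^b$ and $x^a,x^b$ have the same inner product on each of these four sets. So $\langle y^a,y^b\rangle=t$ for all $a<b$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Since $g_2(p)=2\min(p,1-p)$, Jensen's inequality gives $h_2(\delta)=H(\delta/2)$ for $\delta\le1$. Next, $g_3(p)=2\min(p,1-p,1/3)$, and the maximum of $H(p)-3p\log\varphi$ is $\log(1+\varphi^{-3})=\log(2/\varphi)$. Hence
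\[
H(p)\le\log(2/\varphi)+\tfrac32g_3(p)\log\varphi,
\]
with equality at $p=\varphi^{-2}/2$ and at $p=1/2$. It follows that
\[
h_3(\delta)=\log2-(1-3\delta/2)\log\varphi\qquad\text{for }\varphi^{-2}\le\delta\le2/3.
\]

For the lower bound, fix a small $\epsilon>0$ and let $p$ attain $h_r(d/n-\epsilon)$. By Carath\'eodory's theorem we may assume that it takes at most three values $p_l$. Split $[n]$ into blocks of sizes $n_l=n\PP(p=p_l)+O(1)$, and take all vectors with $\lfloor p_ln_l\rfloor$ ones in block $l$. There are $\exp(n\E H(p)-o(n))$ of them. Given $r$ of these vectors, let $j_i$ be the number having a one at $i$. By concavity, their average distance is
\[
\sum_ig_r(j_i/r)\le n\E g_r(p)+O(1)<d.
\]

For the upper bound, put $k=\lfloor n/2\rfloor$ and $t=k-d/2$, so that $0\le t\le k^2/n$. Averaging over translations modulo $2$ gives $M_r(n,d)\le(n+1)m_r(n,k,t)$. By Proposition \ref{prop:main} it remains to check that
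\[
h_r(1/2)\ge\Big(1-\frac1r+\frac1{r^2}\Big)\log2 .
\]
For $r\le4$ this holds because $h_2(1/2)>0.81\log2$, $h_3(1/2)>0.82\log2$, and $g_4\le g_3$. For $r\ge5$ take $p=(1-r^{-1/2})/2$. Then $g_r(p)\le\frac{2r}{r-1}p(1-p)=\frac12$, and
\[
\log2-H(p)=\sum_{j\ge1}\frac{r^{-j}}{2j(2j-1)}\le\frac1{2r}+\frac{\log2-1/2}{r^2}\le\Big(\frac1r-\frac1{r^2}\Big)\log2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slice}]
By taking complements we may assume that $\kappa=k/n\le1/2$. For the lower bound, use the construction above with the two values $p=\max(0,(k-t)/n-\epsilon)$ and $1-p$. As $p\le\kappa\le1-p$, the block sizes and the rounding can be chosen to give total weight $k$.

Since $(k-t)/n\ge\kappa(1-\kappa)$, the upper bound follows from Proposition \ref{prop:main} once we know that
\begin{equation}\label{eq:num}
H(\kappa(1-\kappa))\ge\tfrac12H(\kappa)+\tfrac14\bar H(2\kappa).
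\end{equation}
Write $H(p)=p\log(1/p)+p\ell(p)$, where $\ell(p)=-\frac{1-p}p\log(1-p)$ is decreasing and $\ell(1/2)=\log2$. Using $\ell(\kappa(1-\kappa))\ge\ell(\kappa)$, we find that $H(\kappa(1-\kappa))\ge H(\kappa)-\kappa^2\log(1/\kappa)$. So \eqref{eq:num} follows from
\[
2H(\kappa)-\bar H(2\kappa)\ge4\kappa^2\log(1/\kappa).
\]
For $\kappa\le1/4$ the left side is at least $2\kappa\log2$, which suffices because $2\kappa\log(1/\kappa)\le\log2$. For $1/4\le\kappa\le1/2$ the left side exceeds the right by at least $(1-2\kappa)(2\kappa\log(1/\kappa)-\log2)\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:erdos}]
The sets with more than $(n+t)/2$ elements give the lower bound. For the upper bound it is enough to bound $m_2(n,k,t)$ when $|k-n/2|<t/2$, since the other layers are small enough. If $t\le k^2/n$ we apply Theorem \ref{thm:slice}, noting that $k-t<(n-t)/2$.

Otherwise put $\kappa=k/n$, $\tau=t/n$ and $\lambda=(\kappa-\tau)/(\kappa-\kappa^2)$, so that $0.35<\kappa<0.65$ and $1/5\le\lambda<1$. Choose $n'=\lambda n-O(1)$ and $k'=\lfloor\kappa n'\rfloor$ so that $t'=k'-(k-t)$ is at most $k'^2/n'$. Consider the $k$-sets that have $k'$ elements in a given $n'$-set and a prescribed trace outside it. Averaging over permutations of $[n]$ gives
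\[
m_2(n,k,t)\Big/\binom nk\le m_2(n',k',t')\Big/\binom{n'}{k'}.
\]
Theorem \ref{thm:slice} and the concavity of $H$ now yield
\[
\frac1n\log m_2(n,k,t)\le(1-\lambda)H(\kappa)+\lambda H(\kappa-\kappa^2)+o(1)\le H(\kappa-\lambda\kappa^2)+o(1).
\]
The inequality $\kappa-\lambda\kappa^2\le(1-\tau)/2$ is equivalent to $4\kappa^2-(3+\tau)\kappa+1-\tau\ge0$. This holds for $\tau\le3/10$, since the discriminant $\tau^2+22\tau-7$ is then negative.
\end{proof}

\end{document}
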